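\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,mathtools,times}
\usepackage[compact]{titlesec}
\usepackage{hyperref}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\gL}{\gamma_{\mathrm{L}}}
\newcommand{\Op}{\mathrm{Op}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\numberwithin{equation}{section}
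\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}

\title{The vanishing diffusivity limit of scalar decay rates over the 2D stochastic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a passive scalar with diffusivity $\kappa$, stirred by the two-dimensional
stochastic Navier--Stokes flow under a hypoelliptic forcing that may act on only four
modes. For every $p\ge2$ we prove that the exponential decay rate of the $p$-th moment
of its $L^2$ norm converges as $\kappa\to0$. The limit is positive and finite, and it
equals the rate at which the flow mixes without diffusion. It is either an explicit
Lagrangian stretching exponent or the smaller eigenvalue of a global mode, as predicted
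in the physics literature. For the variance, this identifies the Batchelor scale with
its constant. The proof combines a spectral theory for twisted projective semigroups
under degenerate noise with the propagation of semiclassical measures at the Batchelor
scale.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $w$ be the vorticity of a fluid on $\TT^2=\RR^2/(2\pi\ZZ)^2$ that solves the
stochastic Navier--Stokes equations
\begin{equation}\label{eq:sns}
 \partial_t w+u\cdot\nabla w=\nu\Delta w+\partial_t Z,\qquad u=K*w .
\end{equation}
The viscosity $\nu>0$ is fixed and arbitrary, $K$ is the Biot--Savart kernel, and $Z$
is a Wiener process satisfying the condition of Hairer and Mattingly, see
Assumption~\ref{ass:noise}. The fluid stirs a mean-zero scalar with diffusivity
$\kappa\in[0,1]$:
\begin{equation}\label{eq:scalar}
 \partial_t\zeta^\kappa+u\cdot\nabla\zeta^\kappa=\kappa\Delta\zeta^\kappa,
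 \qquad \zeta^\kappa_t=S^\kappa_t\zeta_0 .
\end{equation}
We are interested in the behavior as $\kappa\to0$ of the decay rates
\begin{equation}\label{eq:gamma}
 \gamma_\kappa(p)=-\lim_{t\to\infty}\frac1t\log\EE\|\zeta^\kappa_t\|^p ,\qquad\kappa>0,
\end{equation}
where $\|\cdot\|$ is the $L^2$ norm. These are, up to sign, the moment Lyapunov
exponents of the cocycle $S^\kappa_t$, whose top Lyapunov exponent $\lambda_1(\kappa)$
is studied in \cite{HPRY,PSR}. The number $\gamma_\kappa(2)$ is the decay rate of the
scalar variance.

Stirring draws the scalar into filaments, and diffusion erases them when they reach the
Batchelor scale $\sqrt\kappa$ \cite{Bat,MD}. The decay rate should therefore be set by
the flow alone: it should have a finite, non-zero limit as $\kappa\to0$. This was
observed numerically by Pierrehumbert \cite{Pie}, and the value of the limit has since
been much debated. Local theories \cite{AFOG,BF} predict, for the variance in two
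dimensions, the value
\begin{equation}\label{eq:gL}
 \gL=-\lim_{t\to\infty}\frac1t\log\EE\,|D\phi_t(x)|^{-1},
\end{equation}
where $\phi_t$ is the Lagrangian flow of $u$. Other studies found that the rate is the
eigenvalue of a mode on the scale of the domain \cite{FH}. Formal asymptotics and
simulations \cite{HV,TAO} indicate that both mechanisms occur and that the slower one
determines the limit.

For Navier--Stokes flows, the available theorems give bounds and no asymptotics. With a
power law forcing on all modes, Bedrossian, Blumenthal and Punshon-Smith
\cite{BBPS1,BBPS2,BBPS3} proved exponential mixing uniformly in $\kappa$, which keeps
the decay rate away from zero. Cooperman and Rowan \cite{CR} proved exponential mixing
with finitely many forced modes. In the other direction, Hairer, Punshon-Smith, Rosati
and Yi \cite{HPRY} showed that $\lambda_1(\kappa)\gtrsim-\kappa^{-3-\ve}$, again for
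power law forcing, and this bounds \eqref{eq:gamma} by the same power of $\kappa$. In
that setting Punshon-Smith and Rosati \cite{PSR} proved, at unit diffusivity, that the
projective process is uniquely ergodic, so that every initial datum decays at the rate
$\lambda_1$. More is known for velocities that are white in time, see
\cite{CC,CDG,Sta}. In particular \cite{CC} gives two-sided uniform bounds on
$\lambda_1(\kappa)$ for a four-mode model.

Our main result is that the limit exists, together with its identification. We write
$\|\cdot\|_s$ for the $H^s$ norm.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass:noise} hold and fix $p\ge2$. For all deterministic $w_0\in H^5$
and all mean-zero $\zeta_0\in L^2\setminus\{0\}$, the limits \eqref{eq:gamma} and
\eqref{eq:gL} exist, the first in $(0,\infty]$, and so does the inviscid mixing rate
\begin{equation}\label{eq:gamma0}
 \gamma_0(p)=-\lim_{t\to\infty}\frac1t\log\EE\|\zeta^0_t\|_{-s}^p,\qquad \frac1p\le s\le1 .
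\end{equation}
None of them depends on $w_0$, $\zeta_0$, $x$ or $s$. Moreover
\begin{equation}\label{eq:limit}
 \lim_{\kappa\to0}\gamma_\kappa(p)=\gamma_0(p),\qquad 0<\gamma_0(p)\le\gL<\infty .
\end{equation}
\end{theorem}

The limit obeys the predicted alternative between local and global control.

\begin{theorem}\label{thm:dichotomy}
In the setting of Theorem~\ref{thm:main}, one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item \emph{Local control.} We have $\gamma_0(p')=\gL$ for all $p'\ge p$.
\item \emph{Global control.} We have $\gamma_0(p)<\gL$. There is a continuous function
$\psi$ on $H^5\times H^{-1/p}$, positive for $\zeta\ne0$ and $p$-homogeneous in $\zeta$,
such that $e^{\gamma_0(p)n}\psi(w_n,\zeta^0_n)$, $n=0,1,\dots$, is a martingale. The
expectation in \eqref{eq:gamma0} is comparable to $e^{-\gamma_0(p)t}$, and
$|\gamma_\kappa(p)-\gamma_0(p)|\le C\kappa^{\vartheta}$ for some $\vartheta>0$ and all
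small $\kappa$.
\end{enumerate}
\end{theorem}

A first consequence is the Batchelor scale in mean square, with its constant.

\begin{corollary}\label{cor:batchelor}
Define the filamentation length by
$\ell_t^2=\EE\|\zeta^\kappa_t\|^2/\EE\|\nabla\zeta^\kappa_t\|^2$. Then
\[
 \lim_{\kappa\to0}\lim_{t\to\infty}\frac1t\int_0^t\frac{\kappa}{\ell_r^{2}}\ud r=\frac{\gamma_0(2)}2 .
\]
In addition, $\limsup_{\kappa\to0}\lambda_1(\kappa)\le-\gamma_0(2)/2$.
\end{corollary}

We also obtain the exact mean-square mixing rate in the negative Sobolev norms of order
at most one. It is expressed through the moment Lyapunov function of the Lagrangian flow,
\begin{equation}\label{eq:Lambda}
 \Lambda(q)=\lim_{t\to\infty}\frac1t\log\EE\,|D\phi_t(x)v|^{-q},\qquad |v|=1 ,
\end{equation}
whose minimum is $\Lambda(1)=-\gL$.

\begin{corollary}\label{cor:mixing}
For $0<s\le\frac12$ and all initial data as in Theorem~\ref{thm:main},
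\[
 -\lim_{t\to\infty}\frac1t\log\EE\|\zeta^0_t\|_{-s}^2=\min\{\gamma_0(2),-\Lambda(2s)\}.
\]
\end{corollary}

These results concern moments of order $p\ge2$. For $0<p<2$ they imply two-sided bounds
on the decay rate that are uniform in small $\kappa$, but we do not prove convergence.
For the almost sure exponent $\lambda_1(\kappa)$ we obtain only the upper bound of
Corollary~\ref{cor:batchelor}. We also do not decide which alternative of
Theorem~\ref{thm:dichotomy} holds for a given forcing, and we give no rate of
convergence under local control, where \cite{HV} predicts a correction of order
$|\log\kappa|^{-2}$.

There are three obstacles to \eqref{eq:limit}. The first is that the perturbation is
singular. The operator $S^0_t$ is unitary while $S^\kappa_t$ is compact, and the two can
be compared directly only up to times of order $|\log\kappa|$. We work in $H^{-1/p}$,
where the $p$-th moment of a high-frequency datum decays at least at the rate $\gL$,
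uniformly in small $\kappa$. Estimates of this type were proved for small Sobolev
exponents and independent random diffeomorphisms in \cite{BFPS,DD}. Here we need the
optimal exponent. Any rate slower than $\gL$ then belongs to an eigenfunction, and it
persists under diffusion by an argument in the spirit of \cite{KL}. For Anosov flows the
analogous stability of resonances is proved in \cite{DZ}.

The second obstacle is to show that the decay is not faster than $\gL$. Under local
control there is no spectral gap to perturb, and a lower bound on the scalar has to
exclude cancellations for all times. We follow the scalar at the Batchelor scale. The
energy inequality keeps a fixed fraction of it at frequencies $O(\kappa^{-1/2})$, unless
it has just decayed very quickly. With probability about $e^{-\gL T}$, a neighborhood of
any given ray, of subexponentially small size, escapes stretching for a time $T$. The
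mass that it carries is measured by a positive semiclassical measure, so nothing can
cancel it. Since $T$ is fixed before $\kappa\to0$, the argument can be iterated.

The third obstacle is that the noise is degenerate, so no strong Feller property is at
hand. We show that the twisted Lagrangian semigroup of \cite{BS,BBPS2} is nevertheless
compact, for every value of the twist. This uses the integration by parts of \cite{HM},
in the qualitative form found in \cite{LLL,PSR}: a compact Jacobian can be approximately
cancelled by a Malliavin derivative with dense range.

\section*{AI Disclosure}

This article, including its proofs, was written by an AI system. It has not been checked
by a human referee.

\section*{Notation}

Lebesgue measure on $\TT^2$ is normalized, $e_k(x)=e^{\iota k\cdot x}$,
$k^\perp=(k_2,-k_1)$ and $\ZZ^2_*=\ZZ^2\setminus\{0\}$. The space $H^s$ consists of the
real mean-zero distributions with $\|f\|_s^2=\sum_k|k|^{2s}|\hat f(k)|^2<\infty$, and
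$\mH=H^0$. We write $P_N$ for the projection onto the modes $|k|\le N$, and
$Q_N=1-P_N$. With $\langle\eta\rangle=(1+|\eta|^2)^{1/2}$ and $\hbar>0$ we set
\[
 \|f\|_{-s,\hbar}^2=\sum_k\langle\hbar k\rangle^{-2s}|\hat f(k)|^2 .
\]
For fixed $\hbar$ this norm is equivalent to $\|f\|_{-s}$. Matrices carry the operator
norm. The letters $n$ and $T$ denote integers. Constants $c,C$ may depend on $\nu$, on
the noise and on $p$.

\section{Preliminaries}

The noise is $Z=\sum_{k\in\ZZ^2_*}\sigma_ke_kW_k$, where $\sigma_k=\sigma_{-k}\ge0$ and
the $W_k$ are standard complex Brownian motions, independent apart from the relation
$W_{-k}=\overline{W_k}$. Its covariance operator is denoted by $\Sigma^2$.

\begin{assumption}\label{ass:noise}
We have $\sum_k|k|^{16}\sigma_k^2<\infty$. The set $\mZ=\{k:\sigma_k\ne0\}$ generates
the group $\ZZ^2$ and contains two vectors of different lengths.
\end{assumption}

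This covers the power law forcings of \cite{PSR}, as well as
$\mZ=\{\pm(1,0),\pm(1,1)\}$. Write $B(f,g)=(K*f)\cdot\nabla g$ and
$\tilde B(f,g)=B(f,g)+B(g,f)$, so that
\[
 \tilde B(e_j,e_k)=c_{j,k}\,e_{j+k},\qquad c_{j,k}=(k^\perp\cdot j)\,(|j|^{-2}-|k|^{-2}).
\]
We use the assumption on $\mZ$ through the following fact
\cite[Proposition~4.4]{HM}.
\begin{itemize}
\item[(G)] A subset of $\ZZ^2_*$ is all of $\ZZ^2_*$ if it contains $\mZ$, and if with
each element $k$ it contains $j+k$ for all $j\in\mZ$ such that $c_{j,k}\ne0$.
\end{itemize}

Equation \eqref{eq:sns} is solved pathwise, and the solution $w\in C([0,T];H^5)$ is a
$C^1$ function of $(w_0,Z)\in H^5\times C([0,T];H^8)$. If a sequence of initial data is
bounded in $H^5$ and converges in $\mH$, then the solutions are bounded in
$C([0,T];H^5)$, they converge in $C([0,T];H^4)$, and they converge in $H^5$ at positive
times. See \cite[Chapter~2]{KS} for this standard theory.

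For a ray $m=(x,\xi)\in\MM=\TT^2\times S^1$ we set
\[
 x_t=\phi_t(x),\qquad \xi_t=D\phi_t(x)^{-\top}\xi,\qquad m_t=(x_t,\xi_t/|\xi_t|).
\]
Since $\det D\phi_t=1$, we have $|\xi_t|=|D\phi_t(x)\xi^\perp|$. The process
$z_t=(w_t,m_t)$ is Markov, and $\partial_tm=Y_w(m)$ for a vector field $Y_w$ on $\MM$
that is linear in $w$. A \emph{Hamiltonian diffeomorphism} is the time-one map of $K*v$
for a smooth path of vorticities $v$. These maps form a group that acts transitively on
the pairs $(x,\xi)\in\TT^2\times(\RR^2\setminus\{0\})$. Likewise the vectors $Y_g(m)$,
with $g$ smooth, span $T_m\MM$.

Tangent vectors $v$ at $z$ are always measured in $\mH\times T_m\MM$. We write $J_{t,1}$
for the derivative of $z_1$ with respect to $z_t$, and $J=J_{0,1}$. For
$h\in L^2([0,1];\mH)$, let $D_h$ be the derivative along the shift of $\partial_tZ$ by
$\Sigma h$. Then
\[
 D_hz_1=Ah,\qquad Ah=\int_0^1J_{t,1}(\Sigma h_t,0)\ud t .
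\]

\subsection{Standing estimates}

Our bounds are expressed through the random variables
\[
 \mM_T=\exp\int_0^T\bigl(\|\nabla u_t\|_{L^\infty}+\|w_t\|_1^{4/3}\bigr)\ud t,
 \qquad \mN_T=1+\sup_{t\le T}\|w_t\|_5 .
\]
Clearly $|\xi_t|^{\pm1}\le\mM_T$ for $t\le T$. The next two lemmas are proved in
Appendix~\ref{app:moments}.

\begin{lemma}\label{lem:path}
The following hold for all $\kappa\in[0,1]$.
\begin{enumerate}[label=(\roman*)]
\item For $|s|\le1$ and $t\le T$ we have $\|S^\kappa_t\|_{H^s\to H^s}\le\mM_T$. The same
bound holds for $(S^0_t)^{-1}$.
\item If $\kappa>0$, then $Q_NS_1^\kappa$ and $S_1^\kappa Q_N$ have norm at most
$\mM_1/(N\sqrt\kappa)$ on $\mH$.
\item For $0\le s<s'\le1$ we have
$\|S^\kappa_T-S^0_T\|_{H^{-s}\to H^{-s'}}\le C_T\mM_T^2\kappa^{(s'-s)/2}$.
\item The operator $J$ is compact. The norms of $J_{t,1}$, and the derivatives of
$\log|\xi_1|$ and of $S^\kappa_1f\in\mH$ along unit vectors $v$ or $h$, are at most
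$C\mM_1^C\mN_1^4$ when $\|f\|_1\le1$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:lyap}
There are $\alpha>0$, $\beta\ge1$ and $\theta\in(0,1)$ such that
$V(w)=e^{\alpha\|w\|^2}+\|w\|_5^\beta$ satisfies, for all $a\ge0$ and $T\ge1$,
\begin{equation}\label{eq:lyap}
 \bigl\|\mM_T^a\,\mN_T^4\,V(w_T)\bigr\|_{L^2(\Omega)}\le C_{a,T}V(w_0)^\theta .
\end{equation}
\end{lemma}

With $\delta_0=\min\{1,\theta^{-1}-1\}$ we deduce that
\begin{equation}\label{eq:lyap2}
 \EE\bigl[\mM_1^aV(w_1)^{1+\delta_0}\bigr]\le C_aV(w_0).
\end{equation}
The lemma also shows that \eqref{eq:sns} has an ergodic stationary measure $\mu$ with
$\int V\ud\mu<\infty$. The exponent $\lambda_1(\kappa)$ is the almost sure limit of
$t^{-1}\log\|S^\kappa_t\|_{\mH\to\mH}$ for $w_0\sim\mu$. Finally we define the
\emph{central regions}
\[
 \mC_R=\{w\in H^5:V(w)\le R\}.
\]
They are convex, and they are compact in the topology of $\mH$, which we always use on
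them.

\section{Non-degeneracy and irreducibility}\label{sec:nondeg}

This section provides the two properties of the noise on which everything else rests. A
\emph{smooth field} is a finite sum $h=\sum_iF_ih_i$, where the $h_i\in L^2([0,1];\mH)$
are deterministic and the $F_i$ are smooth cylindrical functionals of the noise, bounded
together with their derivatives. Its Skorokhod integral $D^*h$ has all moments. For a
$C^1$ functional $F$ of $z$ and of the noise, Gaussian integration by parts reads
\begin{equation}\label{eq:ibp}
 D_v\EE F=\EE\bigl[(D_v-D_h)F\bigr]+\EE\bigl[F\,D^*h\bigr].
\end{equation}
In our applications the required integrability follows from \eqref{eq:lyap}.

\begin{proposition}\label{prop:cancel}
For all $R,\ve>0$ there is $C>0$ with the following property. For every
$z\in\mC_R\times\MM$ and every tangent vector with $\|v\|\le1$, there is a smooth field
$h$ such that
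\[
 \|h\|\le C,\qquad\|D^*h\|_{L^6(\Omega)}\le C,\qquad\|Jv-Ah\|_{L^2(\Omega)}\le\ve .
\]
\end{proposition}

\begin{proposition}\label{prop:support}
Fix any $z_0\in H^5\times\MM$.
\begin{enumerate}[label=(\roman*)]
\item The law of $(w_1,x_1,\xi_1)$ has full support in
$H^5\times\TT^2\times(\RR^2\setminus\{0\})$.
\item Let $\kappa,s\in[0,1]$ and $f\in H^{-s}$. For every $\bar w\in H^5$ and every
Hamiltonian diffeomorphism $\phi$, the point $(\bar w,(e^{\kappa\Delta}f)\circ\phi)$
belongs to the support of the law of $(w_1,S_1^\kappa f)$ in $H^5\times H^{-s}$.
\end{enumerate}
\end{proposition}

\subsection{Dense range of the Malliavin derivative}

The next lemma is of a type that goes back to \cite{MP}. See \cite{CR} for Lagrangian
processes with finitely many forced modes.

\begin{lemma}\label{lem:dense}
For every $z_0$, the range of $A$ is almost surely dense in $\mH\times T_{m_1}\MM$.
\end{lemma}

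\begin{proof}
Almost surely, for every rational $t$, every real combination $g'$ of forced modes is a
limit point in $H^5$ of $\tau^{-1/2}(Z_{t+\tau}-Z_t)$ as $\tau\downarrow0$. Indeed, fix a
ball from a countable base that meets the support of $Z_1$. The events that the rescaled
increment with $\tau=2^{-i}$ lies in this ball have the same positive probability. So
they occur infinitely often with positive probability, and hence almost surely by
Blumenthal's zero-one law. We fix such a path.

Let $(\rho_1,\varpi_1)$ be orthogonal to the range, and set
$(\rho_t,\varpi_t)=J_{t,1}^*(\rho_1,\varpi_1)$. Then $\langle\rho_t,e_j\rangle=0$ for all
$j\in\mZ$ and $t\in[0,1]$. For $g\in H^4$, with pairings extended bilinearly to complex
functions,
\begin{equation}\label{eq:adj}
 -\partial_t\langle\rho_t,g\rangle=\langle\rho_t,\nu\Delta g-\tilde B(w_t,g)\rangle+\varpi_t\cdot Y_g(m_t).
\end{equation}
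In particular $\rho$ is Lipschitz in time with values in $H^{-4}$. The paths $\varpi$ and
$m$ are Lipschitz, and so is $w-Z$ with values in $H^3$.

Suppose that $\langle\rho_t,e_k\rangle$ vanishes identically. Then so does the right side
of \eqref{eq:adj} with $g=e_k$. Taking its increment over $[t,t+\tau]$ gives
$\langle\rho_t,\tilde B(Z_{t+\tau}-Z_t,e_k)\rangle=O(\tau)$. We divide by $\sqrt\tau$ and
obtain $c_{j,k}\langle\rho_t,e_{j+k}\rangle=0$ for all $j\in\mZ$, first for rational $t$
and then for all $t$. By (G) we have $\rho\equiv0$. Now \eqref{eq:adj} shows that
$\varpi_t\cdot Y_g(m_t)=0$ for all $g$, so $\varpi\equiv0$ as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cancel}]
We trivialize $T\MM$ and fix $z$. Suppose that $X\in L^2(\Omega;\mH\times\RR^3)$ is
orthogonal to $Ah$ for all smooth fields $h$. Then $A^*X=0$ almost surely, so $X=0$ by
Lemma~\ref{lem:dense}. Hence for each $(z,v)$ there is a smooth field with
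$\|Jv-Ah\|_{L^2(\Omega)}<\ve$.

Equip the unit ball of vectors $v$ with the weak topology. For fixed $h$, the map
$(z,v)\mapsto Jv-Ah$ is then continuous from a compact set to $L^2(\Omega)$. Indeed, it
is continuous pathwise, because $J$ is compact and depends continuously on $z$, and
\eqref{eq:lyap} applied with H\"older's inequality, as in Appendix~\ref{app:moments},
gives uniform integrability. Finitely many fields $h$ therefore suffice.
\end{proof}

\subsection{A control problem}

We use the saturation argument of \cite{AS}, in the scaling form of \cite{GHM}.

\begin{proof}[Proof of Proposition~\ref{prop:support}]
A control is a piecewise smooth force acting on finitely many forced modes. Call a smooth
$g$ \emph{reachable} if, for every smooth $w_0$ and every $\ve>0$, some control steers
$w_0$ to within $\ve$ of $w_0+g$ in $H^5$, in a time $\tau<\ve$ and with
$\int_0^\tau\|w_t\|_5\ud t<\ve$. Real combinations $g$ of forced modes are reachable, by
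means of the control $g/\tau$. By continuity in the initial datum, the set of reachable
functions is closed under sums. It is also closed under $H^5$ limits within $C^\infty$.

If the line $\RR g$ is reachable, then so is $-B(g,g)$. To see this, let $w$ be the
unforced solution starting from $w_0+\tau^{-1/2}g$, and set
$y_r=w_{\tau r}-\tau^{-1/2}g$. Then
\[
 \partial_ry=-B(g,g)+\tau^{1/2}\bigl(\nu\Delta g-\tilde B(g,y)\bigr)+\tau\bigl(\nu\Delta y-B(y,y)\bigr).
\]
An energy estimate bounds $y$ in $H^7$ on $[0,1]$, uniformly in small $\tau$. So
$y_1=w_0-B(g,g)+O(\tau^{1/2})$ in $H^5$, while
$\int_0^\tau\|w_t\|_5\ud t=O(\tau^{1/2})$. It remains to precede and follow this motion
by the jumps $\pm\tau^{-1/2}g$.

If $g$ and $g'$ are real combinations of $e_{\pm j}$ and of $e_{\pm k}$ respectively,
then $B(g+g',g+g')=\tilde B(g,g')$. By (G) and induction, all trigonometric polynomials
are reachable, and hence so are all smooth functions.

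Now let $v$ be a smooth path of vorticities. A short unforced evolution makes $w_0$
smooth. We then jump to $v_t$ at the points of a fine partition of $[0,1]$, evolve freely
in between, and end with a jump close to $\bar w$. The solution depends continuously on
$Z$, and the primitive of every control lies in the support of the law of $Z$. Hence
\[
 \PP\Bigl(\|w_1-\bar w\|_5+\int_0^1\|w_t-v_t\|_5\ud t<\ve\Bigr)>0\qquad\text{for all }\ve>0 .
\]
The variables $(x_1,\xi_1)$ and $S^\kappa_1f$ depend continuously on $w\in L^1([0,1];H^5)$.
Part (i) follows by transitivity. For (ii), take $v=0$ on $[0,1-\tau]$, let the flow of
$K*v$ transport $g$ to $g\circ\phi$ on $[1-\tau,1]$, and send $\tau\to0$.
\end{proof}

We complement this with an algebraic fact.

\begin{lemma}\label{lem:irred}
Let $s\in[0,1]$. A non-zero closed subspace $F\subseteq H^{-s}$ that is invariant under
composition with Hamiltonian diffeomorphisms is equal to $H^{-s}$.
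\end{lemma}

\begin{proof}
Average $f(x_1+a\cos x_2+b\sin x_2,x_2)$ over independent centered Gaussians $a,b$ of
variance $2t$. The result is $e^{t\partial_1^2}f$. The same can be done in the other
variable, so $F$ and its annihilator in $H^s$ are invariant under $e^{t\Delta}$. If $F$
is proper, there are thus smooth non-zero functions $f\in F$ and $g\perp F$.
Differentiating $\langle f\circ\phi,g\rangle=0$ in $\phi$ gives
$\nabla^\perp(f\circ\phi)\cdot\nabla g\equiv0$ for every $\phi$. This is impossible,
since by transitivity $\nabla(f\circ\phi)$ takes any non-zero value at any given point.
\end{proof}

\section{The Lagrangian moment exponent}\label{sec:lagr}

Here we study the twisted operators
$\mQ_q\varphi(z)=\EE[\,|\xi_1|^{-q}\varphi(z_1)]$. The first result of the section
describes their leading eigenvalue.

\begin{proposition}\label{prop:twist}
For each $q\in\RR$ there are $\Lambda(q)\in\RR$ and a function $0<\psi_q\le V$,
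continuous on every $\mC_R\times\MM$, with $\mQ_q\psi_q=e^{\Lambda(q)}\psi_q$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item We have $e^{-\Lambda(q)n}\mQ_q^nV\le C_q\psi_q+2^{-n}V$ for all $n$.
\item For $R\ge R_0(q)$, $n\ge n_0(q,R)$ and $z\in\mC_R\times\MM$,
\[
 \EE\bigl[|\xi_n|^{-q}\psi_q(z_n);\,V(w_n)\ge R\bigr]\le\tfrac18e^{\Lambda(q)n}\psi_q(z),
 \qquad \EE\bigl[|\xi_n|^{-q};\,V(w_n)<R\bigr]\ge c_{q,R}\,e^{\Lambda(q)n}.
\]
\item The limits \eqref{eq:Lambda} and \eqref{eq:gL} exist. The function $\Lambda$ is
real analytic and strictly convex, $\Lambda(q)=\Lambda(2-q)$, and $\gL=-\Lambda(1)>0$.
\end{enumerate}
\end{proposition}

The second result says that $\gL$ is the price for protecting a whole neighborhood of a
ray from stretching.

\begin{proposition}\label{prop:survive}
Let $\ve>0$. For $R\ge R_0(\ve)$ there are $L,T_0>0$ such that the following holds for
all $T\ge T_0$ and $(w_0,m)\in\mC_R\times\MM$. There is an event $G$ with
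$\PP(G)\ge e^{-(\gL+\ve)T}$, on which $V(w_T)<R$ and every ray $m'=(x',\xi')$ within
distance $e^{-\ve T}$ of $m$ satisfies
\[
 |\xi'_T|\le1,\qquad\int_0^T|\xi'_t|^2\ud t\le L .
\]
\end{proposition}

\subsection{Compactness of the twisted operator}

Let $\mB$ be the Banach space of $C^1$ functions on $H^5\times\MM$ with finite norm
\[
 \|\varphi\|_{\mB}=\sup_z\frac{|\varphi(z)|+\sup_{\|v\|\le1}|D_v\varphi(z)|}{V(w)} .
\]
By Lemma~\ref{lem:path}(iv) and \eqref{eq:lyap}, the operator $\mQ_q$ is bounded on
$\mB$, and on the complexification of $\mB$ it is an entire function of $q$.

\begin{lemma}\label{lem:compact}
For every $q\in\RR$ the operator $\mQ_q$ is compact on $\mB$.
\end{lemma}

\begin{proof}
The unit ball of $\mB$ is equi-Lipschitz on each compact set $\mC_{R'}\times\MM$. So it
suffices to find, for every $\ve>0$, constants $C$ and $R'$ with
\begin{equation}\label{eq:LYcl}
 \|\mQ_q\varphi\|_{\mB}\le\ve\|\varphi\|_{\mB}+C\sup_{\mC_{R'}\times\MM}|\varphi| .
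\end{equation}
Direct differentiation bounds $\mQ_q\varphi$ and its derivative by
$C\|\varphi\|_{\mB}V^\theta$. This is at most $\ve\|\varphi\|_{\mB}V$ outside a central
region $\mC_R$. For $w\in\mC_R$ we use \eqref{eq:ibp} with the field $h$ of
Proposition~\ref{prop:cancel}, and find
\[
 |\mQ_q\varphi|+|D_v\mQ_q\varphi|\le\|\varphi\|_{\mB}\,\EE\bigl[\mM_1^{|q|}V(w_1)\|Jv-Ah\|\bigr]
 +\EE\bigl[X|\varphi(z_1)|\bigr],
\]
where $X=C\mM_1^C\mN_1^4(1+\|h\|+|D^*h|)$. By Cauchy--Schwarz and the choice of $h$, the
first term is an arbitrarily small multiple of $\|\varphi\|_{\mB}$. The variables
$XV(w_1)$ are bounded in $L^{3/2}(\Omega)$. So the event $V(w_1)>R'$ contributes at most
$\ve\|\varphi\|_{\mB}$ to the second term, if $R'$ is large. This proves \eqref{eq:LYcl}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twist}]
The cone of non-negative functions generates $\mB$, because $\sqrt{1+\varphi^2}\in\mB$
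for every $\varphi\in\mB$. The spectral radius of $\mQ_q$ is positive, since
$\mQ_q^n1(z)\ge\exp(-|q|\,\EE\log\mM_n)\ge e^{-Cn}$ for fixed $z$. We denote it by
$e^{\Lambda(q)}$. The Krein--Rutman theorem \cite[Theorem~19.2]{Dei} states that the
spectral radius of a compact operator preserving a closed generating cone is, when
positive, an eigenvalue with an eigenvector in the cone. This gives $\psi_q\ge0$, and we
normalize it so that $\psi_q\le V$. If $\psi_q$ vanished at one point, it would vanish
identically by Proposition~\ref{prop:support}(i). Hence it is bounded below on each
$\mC_R\times\MM$.

It follows that $\mQ_qV\le CV^\theta\le\frac12e^{\Lambda(q)}V+C\psi_q$, and iterating
this gives (i). By \eqref{eq:lyap2} and (i), the first expectation in (ii) is at most
\[
 CR^{-\delta_0}\mQ_q^{n-1}V\le CR^{-\delta_0}e^{\Lambda(q)n}(\psi_q+2^{-n}V),
\]
with $C$ independent of $R$. This proves the first bound in (ii), and the second follows
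from it and the eigenvalue equation. Together (i) and (ii) give \eqref{eq:Lambda} along
integer times, uniformly on each $\mC_R\times\MM$. Real times follow, because
$|\xi_t|$ changes by a factor at most $\mM_1$ over a unit interval. By H\"older's
inequality $\Lambda$ is convex, hence continuous.

The eigenvalue $e^{\Lambda(q)}$ is algebraically simple. Indeed, let $\varphi$ be a real
eigenfunction. By (i) we have $|\varphi|\le C\psi_q$. Put $a=\sup\varphi/\psi_q$. If
$\chi=a\psi_q-\varphi$ were non-zero, it would be another positive eigenfunction. Then
(i) would hold with $\chi$ in place of $\psi_q$, giving $\psi_q\le C\chi$, against the
definition of $a$. A Jordan block is excluded because (i) bounds
$e^{-\Lambda(q)n}\mQ_q^n\varphi$ pointwise for every $\varphi\in\mB$. An isolated simple
eigenvalue of an analytic family of operators is analytic \cite[Chapter~VII]{Kato}, so
$\Lambda$ is real analytic.

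For $E\in SL_2(\RR)$, the change of variables $v\mapsto Ev/|Ev|$ and the fact that $E$
and $E^{-1}$ have the same singular values give
\[
 \int_{S^1}|Ev|^{-q}\ud v=\int_{S^1}|E^{-1}v|^{q-2}\ud v=\int_{S^1}|Ev|^{q-2}\ud v .
\]
Hence $\Lambda(q)=\Lambda(2-q)$. By Proposition~\ref{prop:support}(i) and compactness,
the event $\{V(w_1)<2,\ |\xi_1|<\frac12\}$ has probability at least $c>0$ for all initial
data in $\mC_2\times\MM$. Thus $\Lambda(q)\ge q\log2+\log c$ for $q>0$, and $\Lambda$ is
not constant. Being also analytic, convex and symmetric, it is strictly convex, and so
$\Lambda(1)<\Lambda(0)=0$.

Finally, $|E|^{-1}\le|Ev|^{-1}$, while $\int_{S^1}|Ev|^{-q}\ud v\le C_q|E|^{-q}$ for
$0<q<1$. By Jensen's inequality, the lower and upper exponential growth rates of
$\EE|D\phi_t(x)|^{-1}$ lie between $\Lambda(q)/q$ and $\Lambda(1)$. We let $q\uparrow1$.
\end{proof}

\subsection{Rays that escape stretching}

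\begin{proof}[Proof of Proposition~\ref{prop:survive}]
Let $\ve'$ be a small multiple of $\ve$. Since $\Lambda'(1)=0$, we can choose
$q\in(1,2)$ and $\delta\in(0,q-1)$ such that
\[
 \Lambda(q-\delta)<\Lambda(q),\qquad\Lambda(q+\delta)\le\Lambda(q)+\ve'\delta .
\]
Take $R\ge R_0(q)$ and define the tilted probability measure
\[
 \ud\tilde\PP=e^{-\Lambda(q)T}|\xi_T|^{-q}\frac{\psi_q(z_T)}{\psi_q(z_0)}\ud\PP .
\]
Let $X_n$ be the variable $\mM_1\mN_1$ computed on $[n,n+1]$. The density above is the
terminal value of a martingale. By \eqref{eq:lyap} and Proposition~\ref{prop:twist}(i),
for $n<T$ and $b\in\{0,\pm\delta\}$,
\[
 \tilde\EE\bigl[|\xi_n|^bX_n\bigr]\le C_R\,e^{-\Lambda(q)n}\,\EE\bigl[|\xi_n|^{b-q}V(w_n)\bigr]
 \le C_R\,e^{(\Lambda(q-b)-\Lambda(q))n}.
\]
On $[n,n+1]$ the ratio $|\xi_t|/|\xi_n|$ lies between $X_n^{-1}$ and $X_n$. We apply
Markov's inequality and a union bound over $n$, together with
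Proposition~\ref{prop:twist}(ii). This yields $L_1,c>0$ such that, for large $T$, the
event
\[
 G=\Bigl\{e^{-2\ve'T}\le|\xi_t|\le L_1e^{-ct}\ \text{ for }t\le T,\quad
 \max_{n<T}X_n\le e^{\ve'T},\quad V(w_T)<R\Bigr\}
\]
has $\tilde\PP(G)\ge\frac12$. Undoing the tilt gives
$\PP(G)\ge c_Re^{(\Lambda(q)-4\ve')T}\ge e^{-(\gL+\ve)T}$ for large $T$.

It remains to control nearby rays on $G$. Write $\mathsf v_t=D\phi_t(x)\xi^\perp$, so
that $|\mathsf v_t|=|\xi_t|$. In orthonormal frames whose first vectors are parallel to
$\mathsf v_0$ and $\mathsf v_t$,
\[
 D\phi_t(x)=\begin{pmatrix}|\xi_t|&b_t\\0&|\xi_t|^{-1}\end{pmatrix},\qquad
 \Bigl|\partial_t\frac{b_t}{|\xi_t|}\Bigr|\le2\|\nabla u_t\|_{L^\infty}|\xi_t|^{-2}.
\]
Hence $T$, $\|u_t\|_{C^2}$, $|\xi_t|^{-1}$ and $|D\phi_t(x)^{\pm1}|$ are all bounded on
$[0,T]$ by $\Theta=e^{C\ve'T}$, with an absolute constant $C$. Let $m'$ be at distance
$d\le\Theta^{-8}$ from $m$. By Duhamel's formula, the separation $y_t=x'_t-x_t$ obeys
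\[
 |y_t|\le\Theta d+C\Theta^3\int_0^t|y_r|^2\ud r ,
\]
so $|y_t|\le2\Theta d$ by a continuity argument. The vector
$\mathsf v'_t=D\phi_t(x')\xi'^\perp$ solves the same linear equation as $\mathsf v_t$, up
to an error $O(\Theta^2d)$ in the coefficients. Therefore
\[
 |\mathsf v'_t-\mathsf v_t|\le C\Theta^6d\le\Theta^{-1}\le|\xi_t| ,
\]
and $|\xi'_t|\le2L_1e^{-ct}$ on $[0,T]$. Since $\Theta^8\le e^{\ve T}$ when $\ve'/\ve$ is
small, the proposition follows.
\end{proof}

\section{The scalar at high frequencies}\label{sec:high}

We now transfer the results of Section~\ref{sec:lagr} to the scalar. Fix $p\ge2$. For
functions of $(w,f)\in H^5\times H^{-s}$ we define
\[
 \mP_\kappa\varphi(w,f)=\EE_w\,\varphi(w_1,S^\kappa_1f),\qquad
 U_s=V(w)\|f\|_{-s}^p,\qquad U_{R,N}=\mathbf 1_{\mC_R}(w)\|P_Nf\|^p .
\]
By Minkowski's inequality, $(\mP_\kappa^TU_s)^{1/p}$ is a seminorm in $f$. The two
results of this section bound the evolution from above and from below.

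\begin{proposition}\label{prop:upper}
Let $s\in(0,1)$. There is $C_\star$ such that for every $T\ge1$ there are
$R,N,\kappa_0>0$ for which
\begin{equation}\label{eq:high}
 \mP_\kappa^TU_s(w,f)\le C_\star e^{\Lambda(ps)T}U_s(w,f)
 \qquad\text{if }w\notin\mC_R\text{ or }f=Q_Nf ,
\end{equation}
for all $\kappa\in[0,\kappa_0]$. Consequently, for these $\kappa$,
\begin{equation}\label{eq:LY}
 \mP_\kappa^TU_s\le2^pC_\star e^{\Lambda(ps)T}U_s+C_TU_{R,N}.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:lower}
Let $\ve>0$ and $s\in(0,\frac12)$. For all large $R$, all $T\ge T_0(R)$, all
$\hbar\le\hbar_0(R,T)$ and all $w\in\mC_R$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item If $\kappa=\hbar^2$ and $\|Q_{R/\hbar}f\|\le\frac12\|f\|$, then
$\EE_w\|S^\kappa_Tf\|^p\ge e^{-(\gL+\ve)T}\|f\|^p$.
\item For all $f$, we have
$\EE_w\bigl[\|S^0_Tf\|^p_{-1,\hbar};\,w_T\in\mC_R\bigr]\ge e^{-(\gL+\ve)T}\|f\|^p_{-1,\hbar}$.
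\item For all $f$, we have
$\EE_w\bigl[\|S^0_Tf\|^2_{-s,\hbar};\,w_T\in\mC_R\bigr]\ge e^{(\Lambda(2s)-\ve)T}\|f\|^2_{-s,\hbar}$.
\end{enumerate}
\end{proposition}

Both rest on the following form of Egorov's theorem, proved in
Appendix~\ref{app:egorov}. Let $\overline{\RR^2}$ be the plane with a circle of
directions added at infinity, and let $\XX=\TT^2\times\overline{\RR^2}$. The flow
$(x,\eta)\mapsto(x_t,\eta_t)$, with $\eta_t=D\phi_t(x)^{-\top}\eta$, extends to $\XX$. To
a point of $\XX$ we associate the ray $(x,\xi)$ with $\xi=\eta/|\eta|$, choosing a fixed
direction when $\eta=0$. Then $|\eta_t|=|\eta||\xi_t|$, and the ratio
$\langle\eta\rangle/\langle\eta_t\rangle$ equals $|\xi_t|^{-1}$ at infinity.

\begin{lemma}\label{lem:egorov}
Let $s\in[0,1]$, $\hbar_n\to0$ and $\|f_n\|_{-s,\hbar_n}\to1$. Along a subsequence, there
is a probability measure $\fm$ on $\XX$ such that
\[
 \sum_kb(\hbar_nk)\langle\hbar_nk\rangle^{-2s}|\hat f_n(k)|^2\to\int b(\eta)\ud\fm,
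 \qquad b\in C(\overline{\RR^2}),
\]
and with the following property. Let $u^n$ be divergence-free fields that are bounded in
$C([0,T];H^6)$ and converge to $u$ in $C([0,T];C^1)$. Let $\kappa_n\to0$, and let $S^n$
be the corresponding solution operators of \eqref{eq:scalar}. Then, along the flow of $u$:
\begin{enumerate}[label=(\roman*)]
\item We have $\limsup_n\|S^n_Tf_n\|^2_{-s,\hbar_n}\le\int(\langle\eta\rangle/\langle\eta_T\rangle)^{2s}\ud\fm$.
If $\kappa_n\equiv0$, the limit exists and equality holds.
\item If $s=0$ and $\kappa_n=\hbar_n^2$, then
$\liminf_n\|S^n_Tf_n\|^2\ge\int_{|\eta|<\infty}\exp\bigl(-2\int_0^T|\eta_t|^2\ud t\bigr)\ud\fm$.
\end{enumerate}
\end{lemma}

The measure $\fm$ does not depend on the velocity. In the proofs below it is therefore
deterministic, and the lemma is applied for each realization of the noise.

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
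By Proposition~\ref{prop:twist}(i) we can fix $C_\star$ such that
$\mQ_{ps}^TV\le\frac12C_\star e^{\Lambda(ps)T}V$ for all $T$. Since
$\mP_\kappa^TU_s\le C_TV^\theta\|f\|_{-s}^p$, the bound \eqref{eq:high} holds for
$w\notin\mC_R$ when $R$ is large.

Suppose that for this $R$ there is no suitable pair $N,\kappa_0$. Then \eqref{eq:high}
fails along sequences $\kappa_n\to0$, $w^n\to w$ in $\mC_R$, and $f_n=Q_{N_n}f_n$ with
$N_n\to\infty$ and $\|f_n\|_{-s}=1$. We apply Lemma~\ref{lem:egorov} to
$\hbar_n^{-s}f_n$ with $\hbar_n=N_n^{-1/2}$. The measure $\fm$ is carried by the circle
at infinity. Put $M_n=N_n^{3/4}$. On frequencies above $M_n$, the ratio of the norms
$\|\cdot\|_{-s}$ and $\hbar_n^{-s}\|\cdot\|_{-s,\hbar_n}$ tends to one. The remaining
frequencies are negligible, because by Lemma~\ref{lem:path}(i)
\[
 \|P_{M_n}S_T^nf_n\|_{-s}\le M_n^{1-s}\|S^n_Tf_n\|_{-1}\lesssim(M_n/N_n)^{1-s}\to0 .
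\]
Hence, almost surely,
\[
 \limsup_n\|S^n_Tf_n\|_{-s}^p\le\Bigl(\int|\xi_T|^{-2s}\ud\fm\Bigr)^{p/2}\le\int|\xi_T|^{-ps}\ud\fm .
\]
The last step is Jensen's inequality, which requires $p\ge2$. We have
$V(w^n_T)\to V(w_T)$, and \eqref{eq:lyap} gives uniform integrability. So
\[
 \limsup_n\mP^T_{\kappa_n}U_s(w^n,f_n)\le\int\mQ_{ps}^TV\ud\fm\le\tfrac12C_\star e^{\Lambda(ps)T}V(w).
\]
Since $V(w)\le\liminf_nV(w^n)$, this is a contradiction. To obtain \eqref{eq:LY}, split
$f=P_Nf+Q_Nf$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Take $R$, $L$ and $T$ as in Proposition~\ref{prop:survive}, with a small multiple $\ve'$
of $\ve$ in place of $\ve$. If one of the statements fails for arbitrarily small $\hbar$,
it fails along sequences $\hbar_n\to0$, $w^n\to w$ in $\mC_R$, and normalized $f_n$. Let
$\fm$ be the measure of Lemma~\ref{lem:egorov}.

In case (i) we have $\fm(|\eta|\le R)\ge\frac34$. Since $\MM$ has dimension three, there
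is a ball in $\MM$ of radius $e^{-\ve'T}$ whose rays carry a part of $\{|\eta|\le R\}$ of
mass at least $ce^{-3\ve'T}$. Let $G$ be the event of Proposition~\ref{prop:survive} for
$w$ and the center of this ball. On $G$, Lemma~\ref{lem:egorov}(ii) gives
$\liminf_n\|S^n_Tf_n\|^2\ge ce^{-3\ve'T}e^{-2LR^2}$. By Fatou's lemma,
\[
 \liminf_n\EE\|S^n_Tf_n\|^p\ge c_R\,e^{-(\gL+\ve'+3p\ve'/2)T}.
\]
This exceeds $e^{-(\gL+\ve)T}$ for $T\ge T_0(R)$, a contradiction.

In case (ii) we choose the ball in the same way, with no restriction on $|\eta|$. On $G$
we have $\langle\eta_T\rangle\le\langle\eta\rangle$ over this ball, and $w^n_T\in\mC_R$
for large $n$. We conclude as before, using Lemma~\ref{lem:egorov}(i).

In case (iii) we use that
\[
 \bigl(\langle\eta\rangle/\langle\eta_T\rangle\bigr)^{2s}\ge\min\{1,|\xi_T|^{-2s}\}\ge|\xi_T|^{-2s}-|\xi_T|^{-1}.
\]
By Fatou's lemma and Proposition~\ref{prop:twist}, the lower limit of the expectations is
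at least $c_Re^{\Lambda(2s)T}-C_Re^{\Lambda(1)T}$. Since $\Lambda(2s)>\Lambda(1)$, this
is again a contradiction for large $T$.
\end{proof}

\section{The principal eigenfunction}\label{sec:eigen}

For $s\in[0,1)$ write $\|\varphi\|_{U_s}=\sup|\varphi|/U_s$. The sequence
$\|\mP_\kappa^nU_s\|_{U_s}$ is finite and submultiplicative, so we may define
\[
 \Gamma(\kappa,s)=\lim_{n\to\infty}\frac1n\log\|\mP^n_\kappa U_s\|_{U_s}
 =\inf_{n\ge1}\frac1n\log\|\mP^n_\kappa U_s\|_{U_s}\in[-\infty,\infty).
\]
We say that the pair $(\kappa,s)$ has a \emph{gap} in either of the following cases:
\[
 \kappa>0,\ \ s=0,\ \ \Gamma(\kappa,0)>-\infty;\qquad\qquad
 \kappa=0,\ \ s\in(0,1),\ \ \Gamma(0,s)>\Lambda(ps).
\]
The aim of this section is the following result.

\begin{proposition}\label{prop:eigen}
Suppose that $(\kappa,s)$ has a gap, and write $\mP=\mP_\kappa$, $U=U_s$ and
$\Gamma=\Gamma(\kappa,s)$. There is a continuous function $\psi\le U$ with
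$\mP\psi=e^\Gamma\psi$, such that $\psi^{1/p}(w,\cdot)$ is a norm for every $w$.
Moreover:
\begin{enumerate}[label=(\roman*)]
\item For all $R,N,\ve>0$ there is $C$ with $U_{R,N}\le\ve U+C\psi$.
\item We have $\mP^nU\le Ce^{\Gamma n}U$ for all $n$.
\item For all $w$ and $f\ne0$ there are $R,N,c>0$ with
$\mP^nU_{R,N}(w,f)\ge ce^{\Gamma n}$ for all $n$.
\end{enumerate}
\end{proposition}

Since $U_{R,N}\le CU_{s'}$, part (iii) shows that
\begin{equation}\label{eq:compare}
 \Gamma(\kappa,s)\le\Gamma(\kappa,s')\quad\text{for all }s'\in[0,1),\quad\text{whenever }(\kappa,s)\text{ has a gap}.
\end{equation}

We begin with a gradient estimate. Set $\varphi_n(w,f)=\EE_w\|S_n^\kappa f\|_{-s}^p$. By
Duhamel's formula these functions are continuously differentiable in $f\in H^{-s}$, and
also in $w$ when $f\in H^1$. Define
\[
 [\varphi]=\sup\frac{|D_v\varphi(w,f)|}{V(w)\|f\|_1^p},
\]
where the supremum runs over $w$, over $f\in H^1$, and over variations $v$ of $w$ with
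$\|v\|\le1$.

\begin{lemma}\label{lem:grad}
For every $\ve>0$ there is $C$ such that $[\mP\varphi]\le\ve[\varphi]+C\|\varphi\|_U$ for
all finite combinations $\varphi$ of the $\varphi_n$ with non-negative coefficients.
\end{lemma}

\begin{proof}
Since $\varphi^{1/p}$ is a seminorm in $f$, the derivative of $\varphi$ with respect to
$f$ in a direction $g$ is at most $p\|\varphi\|_UV\|f\|_{-s}^{p-1}\|g\|_{-s}$. Let
$\|f\|_1=1$, and apply \eqref{eq:ibp} to $F=\varphi(w_1,S_1^\kappa f)$. By
Lemma~\ref{lem:path},
\[
 |D_v\mP\varphi|\le[\varphi]\,\EE\bigl[\mM_1^pV(w_1)\|Jv-Ah\|\bigr]
 +C\|\varphi\|_U\,\EE\bigl[\mM_1^C\mN_1^4V(w_1)(1+\|h\|+|D^*h|)\bigr].
\]
Outside a large central region we take $h=0$ and use that $\theta<1$ in \eqref{eq:lyap}.
Inside it we take $h$ from Proposition~\ref{prop:cancel}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:eigen}]
For every $\ve>0$ there are $T,R,N,C$ such that
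\begin{equation}\label{eq:gap}
 e^{-\Gamma T}\mP^TU\le\ve U+CU_{R,N}.
\end{equation}
For $\kappa=0$ this is \eqref{eq:LY} with $T$ large. For $\kappa>0$ it holds with $T=1$,
by Lemma~\ref{lem:path}(ii) and \eqref{eq:lyap}.

\emph{Construction.} For $\lambda>\Gamma$ set $\Psi_\lambda=\sum_{n\ge0}e^{-\lambda n}\varphi_n$.
We claim that $\|\Psi_\lambda\|_U\to\infty$ as $\lambda\downarrow\Gamma$. Otherwise
$\sum_ne^{-\Gamma n}\varphi_n\le CU$. Write $\tilde\mP=e^{-\Gamma T}\mP^T$, with $T$ from
\eqref{eq:gap} for $\ve=\frac12$. Since $U_{R,N}\le C\varphi_0$, the sums
$G_n=\sum_{j<n}\tilde\mP^jU$ satisfy $G_{n+1}\le\frac12G_n+CU$. Their limit $G$ obeys
$U\le G\le C'U$ and $\tilde\mP G=G-U\le(1-1/C')G$. Thus $\|\tilde\mP^nU\|_U$ decays
exponentially, against the definition of $\Gamma$.

Put $\psi_\lambda=\Psi_\lambda/\|\Psi_\lambda\|_U$. Then $\psi_\lambda\le U$, the function
$\psi_\lambda^{1/p}$ is a seminorm in $f$, and
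$\|\psi_\lambda-e^{-\lambda}\mP\psi_\lambda\|_U\to0$. We apply Lemma~\ref{lem:grad} with
$\ve=\frac12e^\Gamma$ inductively to the partial sums of $\Psi_\lambda$. This shows that
$\psi_\lambda(\cdot,f)$ is Lipschitz on each $\mC_R$, uniformly in $\lambda$ and in $f$
from bounded subsets of $H^1$. By Arzel\`a--Ascoli, a subsequence converges uniformly on
$\mC_R\times F$, for every $R$ and every compact set $F\subset H^{-s}$. The limit $\psi$
is continuous on these sets, and $\mP\psi=e^\Gamma\psi$ by dominated convergence.

By \eqref{eq:gap}, for every $\ve>0$ there are $R,N,C$ such that
\begin{equation}\label{eq:local}
 \psi_\lambda\le2\ve U+CU_{R,N}\quad\text{for }\lambda\text{ close to }\Gamma,
 \qquad\text{and hence}\qquad\psi\le2\ve U+CU_{R,N}.
\end{equation}
Take $2\ve=2^{-p}$, and choose $(w,f)$ with $\|f\|_{-s}=1$ and
$\psi_\lambda^{1/p}\ge\frac34U^{1/p}$. By \eqref{eq:local} we have $w\in\mC_R$ and
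$\psi_\lambda^{1/p}(w,Q_Nf)\le\frac12V(w)^{1/p}$. So
$\psi_\lambda^{1/p}(w,P_Nf)\ge\frac14$. The points $(w,P_Nf)$ lie in a fixed compact set,
and therefore $\psi\not\equiv0$.

\emph{Positivity.} Suppose that $\psi(w,f)=0$ with $f\ne0$. Then
$\psi(w_1,S_1^\kappa f)=0$ almost surely. By Proposition~\ref{prop:support}(ii), the
function $e^{\kappa\Delta}f$ belongs to
\[
 \{g\in H^{-s}:\psi(\bar w,g\circ\phi)=0\text{ for all }\bar w\text{ and all Hamiltonian }\phi\}.
\]
This is a closed invariant subspace, so $\psi\equiv0$ by Lemma~\ref{lem:irred}. We have
just excluded this.

\emph{The bounds.} If (i) fails, there are $w^n\to w$ in $\mC_R$ and unit vectors
$f_n\rightharpoonup f$ in $H^{-s}$, with $\|P_Nf_n\|^p\ge\ve$ and $\psi(w^n,f_n)\to0$.
Then $f\ne0$. By \eqref{eq:local} we have $\psi(w^n,f_n-f)\to0$. So $\psi(w,f)=0$, a
contradiction. Combining (i) with \eqref{eq:gap} gives
$e^{-\Gamma T}\mP^TU\le\frac12U+C\psi$ for some $T$, and iterating this proves (ii).
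Finally, by \eqref{eq:local} and (ii),
\[
 e^{\Gamma n}\psi=\mP^n\psi\le2\ve Ce^{\Gamma n}U+C_\ve\mP^nU_{R,N}.
\]
This yields (iii) if $\ve$ is small compared with $\psi(w,f)/U(w,f)$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

Throughout this section $s=1/p$, so that $\Lambda(ps)=-\gL$. We set
\[
 \gamma_\kappa=-\Gamma(\kappa,0)\quad\text{for }\kappa>0,\qquad\gamma_0=-\Gamma(0,1/p).
\]
We first identify these numbers with the limits in Theorem~\ref{thm:main}, and then we
compare them.

\subsection{The rates at fixed diffusivity}

\begin{lemma}\label{lem:rates}
For all initial data, \eqref{eq:gamma} and \eqref{eq:gamma0} hold with
$\gamma_\kappa(p)=\gamma_\kappa\ge p\kappa$ and $\gamma_0(p)=\gamma_0$. Moreover
$0<\gamma_0\le\gL$.
\end{lemma}

\begin{proof}
The definition of $\Gamma$ bounds the moments from above. Let $\kappa>0$. Then either
$\gamma_\kappa=\infty$, or Proposition~\ref{prop:eigen}(iii) gives the matching lower
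bound. Real times follow because $\|\zeta_t^\kappa\|$ is decreasing, and the Poincar\'e
inequality gives $\gamma_\kappa\ge p\kappa$.

Let $\kappa=0$. We iterate Proposition~\ref{prop:lower}(ii), with $R\ge V(w_0)$, by means
of the Markov property. This gives
\[
 \EE\bigl[\|\zeta^0_{nT}\|_{-1}^p;\,w_{nT}\in\mC_R\bigr]\ge ce^{-(\gL+\ve)nT}.
\]
Hence $\gamma_0\le\gL$, and we have the required lower bound when $\gamma_0=\gL$. If
$\gamma_0<\gL$, then $(0,1/p)$ has a gap, and Proposition~\ref{prop:eigen}(ii)--(iii)
shows that the expectation in \eqref{eq:gamma0} is comparable to $e^{-\gamma_0n}$ at
integer times. In both cases the bounds extend to real times by Lemma~\ref{lem:path}(i)
and \eqref{eq:lyap}, since $\EE_w\mM_T^{-p}$ is bounded below on $\mC_R$.

It remains to prove that $\gamma_0>0$, and we may assume that $\gamma_0<\gL$. Let $\psi$
be the eigenfunction and set $\Psi(w)=\max_{\|f\|\le1}\psi(w,f)$. The maximum is attained
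at some $f_w$, because the unit ball of $\mH$ is compact in $H^{-s}$. By the
Riemann--Lebesgue lemma, the shears $(x_1+a\sin x_2,x_2)$ make a function converge weakly
to its average in $x_1$ as $a\to\infty$. A second shear does the same in $x_2$. So there
are Hamiltonian diffeomorphisms for which $\|f_w\circ\phi\|_{-s}$ is arbitrarily small. By
Proposition~\ref{prop:support}(ii) we have $\psi(w_1,S^0_1f_w)<\Psi(w_1)$ with positive
probability. As $S_1^0$ is unitary, it follows that
\[
 e^{-\gamma_0}\Psi(w)=\EE_w\psi(w_1,S_1^0f_w)<\EE_w\Psi(w_1).
\]
Integration against $\mu$ gives $e^{-\gamma_0}<1$.
\end{proof}

\subsection{The vanishing diffusivity limit}

The next two lemmas settle the case of local control, and the third one the case of
global control.

\begin{lemma}\label{lem:limsup}
We have $\limsup_{\kappa\to0}\gamma_\kappa\le\gL$.
\end{lemma}

\begin{proof}
Fix $\ve>0$ and put $\varrho=e^{-\gL-2\ve}$ and $\hbar=\sqrt\kappa$. Start from $w_0=0$
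and $\zeta_0=\cos x_1$, and define
\[
 b_n=\EE\bigl[V(w_n)\|\zeta_n^\kappa\|^p\bigr],\qquad
 a_n=\EE\bigl[\|\zeta_n^\kappa\|^p;\ w_n\in\mC_R,\ \|Q_{R/\hbar}\zeta_n^\kappa\|\le\tfrac12\|\zeta_n^\kappa\|\bigr].
\]
By \eqref{eq:lyap2}, the event $w_n\notin\mC_R$ contributes at most
$CR^{-\delta_0}b_{n-1}$ to $b_n$. If the frequency condition in $a_n$ fails,
Lemma~\ref{lem:path}(ii) gives $\|\zeta^\kappa_n\|\le2\mM\|\zeta^\kappa_{n-1}\|/R$, where
$\mM$ is computed on $[n-1,n]$. This event contributes at most $CR^{-p}b_{n-1}$. We can
thus fix a large $R$, independent of $\kappa$, such that
\begin{equation}\label{eq:ab}
 b_n\le Ra_n+\tfrac12\varrho\,b_{n-1},\qquad n\ge1 .
\end{equation}
Next we fix $T$ with $e^{\ve T}\ge2R$, large enough for Proposition~\ref{prop:lower}(i).
For all small $\kappa$, that proposition and the Markov property give
\begin{equation}\label{eq:ba}
 b_{n+T}\ge e^{-(\gL+\ve)T}a_n\ge2R\varrho^Ta_n .
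\end{equation}

Write $c_n=\varrho^{-n}b_n$. Since $a_0=b_0$, we have $c_T\ge c_0$. Whenever
$c_n\ge c_{n-1}$, the bound \eqref{eq:ab} gives $b_n\le2Ra_n$, and then $c_{n+T}\ge c_n$
by \eqref{eq:ba}. Now let $n_0=0$, and let $n_{j+1}$ be the first time $n>n_j$ with
$c_n\ge c_{n_j}$. By minimality $c_{n_{j+1}}\ge c_{n_{j+1}-1}$, so by induction all the
$n_j$ are finite. Therefore $b_n\ge\varrho^nb_0$ for infinitely many $n$, and
$\gamma_\kappa\le\gL+2\ve$.
\end{proof}

\begin{lemma}\label{lem:liminf}
We have $\liminf_{\kappa\to0}\gamma_\kappa\ge\gamma_0$.
\end{lemma}

\begin{proof}
Fix $T$ and let $R,N$ be as in Proposition~\ref{prop:upper}. Split $f=P_Nf+Q_Nf$. The
high modes, and the case $w\notin\mC_R$, are covered by \eqref{eq:high}. On the low modes
we replace $S_T^\kappa$ by $S^0_T$, using Lemma~\ref{lem:path}(iii). This gives
\[
 \limsup_{\kappa\to0}\|\mP^T_\kappa U_s\|_{U_s}^{1/p}\le\|\mP^T_0U_s\|_{U_s}^{1/p}+(C_\star e^{-\gL T})^{1/p}.
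\]
Since $\Gamma$ is an infimum over $T$, sending $T\to\infty$ shows that
\[
 \limsup_{\kappa\to0}\Gamma(\kappa,s)\le\max\{-\gamma_0,-\gL\}=-\gamma_0 .
\]
Finally $\Gamma(\kappa,0)\le\Gamma(\kappa,s)$ by \eqref{eq:compare}.
\end{proof}

\begin{lemma}\label{lem:global}
If $\gamma_0<\gL$, then $|\gamma_\kappa-\gamma_0|\le C\kappa^\vartheta$ for some
$\vartheta>0$ and all small $\kappa$.
\end{lemma}

\begin{proof}
Choose $s'\in(s,1)$ with $\Lambda(ps')<-\gamma_0$. By \eqref{eq:compare} we have
$\Gamma(0,s')\ge-\gamma_0$, so $(0,s')$ has a gap as well. A second application of
\eqref{eq:compare} gives $\Gamma(0,s')=-\gamma_0$. Let $\psi\le U_{s'}\le U_s$ be the
eigenfunction for $(0,s')$.

By \eqref{eq:LY} and Proposition~\ref{prop:eigen}(i), there are $T$ and $C_1$ such that,
with $r=e^{-\gamma_0T}$ and for all small $\kappa$,
\[
 \mP^T_\kappa U_s\le\tfrac12rU_s+C_1\psi .
\]
The norm $\psi^{1/p}$ is dominated by $V^{1/p}\|\cdot\|_{-s'}$. Hence
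Lemma~\ref{lem:path}(iii) and \eqref{eq:lyap} give, with $\vartheta=(s'-s)/2$,
\[
 |\mP^T_\kappa\psi-r\psi|=|\mP_\kappa^T\psi-\mP_0^T\psi|\le C_2\kappa^\vartheta U_s .
\]
Fix initial data, and let $a_n$ and $b_n$ be the values of $\mP_\kappa^{nT}\psi$ and
$\mP_\kappa^{nT}U_s$ at these data. Then $a_n\le b_n$ and
\[
 |a_{n+1}-ra_n|\le C_2\kappa^\vartheta b_n,\qquad b_{n+1}\le\tfrac12rb_n+C_1a_n .
\]
Take $M=\max\{4C_1/r,\,b_0/a_0\}$, and let $\kappa$ be so small that
$C_2M\kappa^\vartheta\le r/4$. If $b_n\le Ma_n$, then $a_{n+1}\ge\frac34ra_n$ and
$b_{n+1}\le\frac34rMa_n$. So $b_n\le Ma_n$ for all $n$, and
$|a_{n+1}/a_n-r|\le C_2M\kappa^\vartheta$. On the other hand, $\gamma_\kappa$ is finite by
Lemma~\ref{lem:limsup}. Proposition~\ref{prop:eigen} for the pair $(\kappa,0)$ then shows
that $b_n$ is comparable to $e^{-\gamma_\kappa nT}$. Comparing the two growth rates
proves the lemma.
\end{proof}

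\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:dichotomy}]
The existence of the limits and the inequalities in \eqref{eq:limit} are contained in
Proposition~\ref{prop:twist}(iii) and Lemma~\ref{lem:rates}.

If $\gamma_0(p)=\gL$, the convergence follows from Lemmas~\ref{lem:limsup}
and~\ref{lem:liminf}. Since $\|\zeta^0_t\|_{-1}\le\|\zeta_0\|$, the function
$p\mapsto\gamma_0(p)$ is non-decreasing. It is bounded by $\gL$, so we obtain
Theorem~\ref{thm:dichotomy}(i).

If $\gamma_0(p)<\gL$, the convergence and its rate are given by Lemma~\ref{lem:global}.
The other claims of Theorem~\ref{thm:dichotomy}(ii) follow from
Proposition~\ref{prop:eigen} and the proof of Lemma~\ref{lem:rates}.
\end{proof}

\subsection{The Batchelor scale and the mixing rates}

\begin{proof}[Proof of Corollaries~\ref{cor:batchelor} and~\ref{cor:mixing}]
Let $p=2$. The energy identity reads
$\partial_t\log\EE\|\zeta^\kappa_t\|^2=-2\kappa\ell_t^{-2}$, so the first claim of
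Corollary~\ref{cor:batchelor} follows from Theorem~\ref{thm:main}. Nash's inequality
bounds $S^\kappa_1$ from $L^2$ to $L^\infty$ independently of the divergence-free drift.
Its Hilbert--Schmidt norm is therefore at most a deterministic constant $C_\kappa$. We
sum Proposition~\ref{prop:eigen}(ii) over an orthonormal basis and find, for
$w_0\sim\mu$ and small $\kappa$,
\[
 \EE\|S^\kappa_{n+1}\|_{\mathrm{HS}}^2\le Ce^{-\gamma_\kappa n}\,\EE\bigl[V(w_1)\|S^\kappa_1\|^2_{\mathrm{HS}}\bigr]\le C'e^{-\gamma_\kappa n}.
\]
By Jensen's inequality $\lambda_1(\kappa)\le-\gamma_\kappa/2$, which proves the second
claim.

For Corollary~\ref{cor:mixing} it suffices to consider $0<s<\frac12$. Either
$\Gamma(0,s)\le\Lambda(2s)$, or $(0,s)$ has a gap and $\Gamma(0,s)\le-\gamma_0(2)$ by
\eqref{eq:compare}. This bounds $\EE\|\zeta_t^0\|_{-s}^2$ from above. The two matching
lower bounds follow from $\|\cdot\|_{-s}\ge\|\cdot\|_{-1/2}$, and from iterating
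Proposition~\ref{prop:lower}(iii) as in the proof of Lemma~\ref{lem:rates}.
\end{proof}

\appendix

\section{Moment bounds}\label{app:moments}

\begin{proof}[Proof of Lemma~\ref{lem:path}]
The norm $\|\zeta\|$ does not increase, and
$\partial_t\|\zeta\|_1^2\le2\|\nabla u\|_{L^\infty}\|\zeta\|_1^2$. The adjoint of
$S_t^\kappa$ solves an equation of the same form, and it equals the inverse when
$\kappa=0$. Duality and interpolation give (i).

Since $2\kappa\int_0^1\|\zeta_t\|_1^2\ud t\le\|\zeta_0\|^2$, there is $t\le1$ with
$\sqrt\kappa\|\zeta_t\|_1\le\|\zeta_0\|$. So
$\sqrt\kappa\|\zeta_1\|_1\le\mM_1\|\zeta_0\|$, and (ii) follows with the help of the
adjoint. Duhamel's formula gives
$\|S^\kappa_T-S^0_T\|_{H^1\to H^{-1}}\le\kappa T\mM_T^2$. Interpolation with (i) proves
(iii).

For (iv), let $\partial_tv=\nu\Delta v-\tilde B(w,v)$. The bound
$|\langle v,B(v,w)\rangle|\le C\|v\|^{3/2}\|v\|_1^{1/2}\|w\|_1$ and Young's inequality
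give $\|v_t\|\le\mM_1^C\|v_0\|$. For $0\le r\le1$ we have
$\|\tilde B(w,v)\|_{r-1}\le C\|w\|_5\|v\|_r$. Three applications of Duhamel's formula,
each gaining half a derivative, yield
\[
 \|K*v_t\|_{C^1}\le C\|v_t\|_{3/2}\le Ct^{-3/4}\mM_1^C\mN_1^3\|v_0\| .
\]
In particular $J$ is compact. We insert this bound in the linearized equations for $x_t$
and $\xi_t$, where the term containing $\nabla^2u$ costs one more power of $\mN_1$. We
also insert it in the formula $-\int_0^1S^\kappa_{t,1}B(v_t,S^\kappa_tf)\ud t$ for the
derivative of $S^\kappa_1f$. Variations of the noise are superpositions of such
variations started at later times.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lyap}]
We use two standard estimates. The first is \cite[Lemma~4.10]{HM}, whose proof uses only
that the covariance is of trace class. It states that for all small $\alpha'>0$
\[
 \EE e^{\alpha'\|w_T\|^2}\le Ce^{\alpha'e^{-\nu T}\|w_0\|^2},\qquad
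 \EE\exp\Bigl(\alpha'\nu\int_0^T\|w_t\|_1^2\ud t\Bigr)\le C_Te^{\alpha'\|w_0\|^2}.
\]
The second consists of the polynomial Sobolev bounds of \cite[Section~2.4]{KS}. With
$X=1+\sup_{t\le T}t^3\|w_t\|_5$, there is a constant $c_0$ such that for all $m\ge1$
\[
 \EE X^m\le C_{m,T}(1+\|w_0\|)^{c_0m},\qquad\EE\mN_T^m\le C_{m,T}(1+\|w_0\|_5)^{c_0m}.
\]
Splitting the Fourier series of $w$ at the frequency $1+\|w\|_2$ gives, for every
$\ve>0$,
\[
 \|\nabla u\|_{L^\infty}+\|w\|_1^{4/3}\le\ve\|w\|_1^2+C_\ve\log(e+\|w\|_2).
\]
Hence $\mM_T^a\le CX^C\exp(a\ve\int_0^T\|w_t\|_1^2\ud t)$. For small $\alpha$, all
$m\ge1$ and all $\ve>0$ we obtain
\[
 \|\mM_T^a\|_{L^m}\le CV(w_0)^{\ve},\qquad\|\mN_T^4\|_{L^m}\le CV(w_0)^{4c_0/\beta},\qquad
 \|V(w_T)\|_{L^4}\le CV(w_0)^{e^{-\nu}}.
\]
We choose $\beta$ with $4c_0/\beta+e^{-\nu}<1$ and apply H\"older's inequality. The first
two bounds also show that all moments of $\mM_T$ and $\mN_T$ are bounded on central
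regions.
\end{proof}

\section{Propagation of semiclassical measures}\label{app:egorov}

This appendix proves Lemma~\ref{lem:egorov}. The argument is the usual one for defect
measures \cite{Ger}, \cite[Chapter~5]{Zwo}. We include it because the velocity has finite
regularity and because of the diffusion term.

\begin{proof}[Proof of Lemma~\ref{lem:egorov}]
We drop the index $n$. Let $b_\hbar$ be the Fourier multiplier with symbol $b(\hbar k)$.
For a finite sum $a=\sum\chi(x)b(\eta)$, with $\chi$ smooth on $\TT^2$ and $b$ smooth on
$\overline{\RR^2}$, put $\Op(a)=\sum\chi b_\hbar$. The commutators $[\chi,b_\hbar]$ are
$O(\hbar)$ on $L^2$. Hence for every bounded sequence $g$ in $L^2$, the pairings
$\langle\Op(a)g,g\rangle$ converge along a subsequence to $\int a\ud\fm$, for a
non-negative measure $\fm$ on $\XX$. The same holds for sequences in
$L^2([0,T]\times\TT^2)$. Let $\omega(\eta)=\langle\eta\rangle^{-s}$, and define $\fm$ as
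the measure of $\omega_\hbar f$.

The generator of the flow on $\XX$ is
$\mathsf H=u\cdot\nabla_x-(\partial_ju_l)\,\eta_l\,\partial_{\eta_j}$. It is a $C^1$
vector field up to the boundary. In Fourier variables,
\[
 [b_\hbar,u\cdot\nabla]e_k=\sum_j\iota(\hat u(j)\cdot k)\bigl(b(\hbar k+\hbar j)-b(\hbar k)\bigr)e_{k+j}.
\]
We expand the difference to first order and use Peetre's inequality. The remainder,
multiplied by $|k|$, is $O(\hbar|j|^3)$. For $b=\omega$, after division by
$\omega(\hbar k)$, it is $O(\hbar|j|^4)$. Since $\sum_j|j|^4|\hat u(j)|\le C\|u\|_6$, we
obtain, as operators on $L^2$,
\[
 [\Op(a),u\cdot\nabla]=-\Op(\mathsf Ha)+O(\hbar),\qquad
 [\omega_\hbar,u\cdot\nabla]\omega_\hbar^{-1}=-\Op(\mathsf H\log\omega)+O(\hbar).
\]
The function $g_t=\omega_\hbar S_tf$ therefore solves
\[
 \partial_tg=\kappa\Delta g-u\cdot\nabla g+\Op(\mathsf H\log\omega)g+O(\hbar\|g\|),
\]
and $\sup_t\|g_t\|^2+\kappa\int_0^T\|\nabla g_t\|^2\ud t$ is bounded.

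After a further extraction, let $\fm_T$, $\fm_t\ud t$ and $\mathfrak d$ be the measures of
$g_T$, of $g$ and of $\sqrt{2\kappa}\nabla g$. In the time derivative of
$\langle\Op(a)g,g\rangle$, the diffusion contributes
\[
 -2\kappa\langle\Op(a)\nabla g,\nabla g\rangle+O(\kappa\|g\|\|\nabla g\|),
\]
and the time integral of the last term is $O(\sqrt\kappa)$. Passing to the limit, we find
\begin{equation}\label{eq:weak}
 \int a_T\ud\fm_T=\int a_0\ud\fm+\int_0^T\!\!\int\bigl(\partial_ta+\mathsf Ha+2a\,\mathsf H\log\omega\bigr)\ud\fm_t\ud t-\int a\ud\mathfrak d .
\end{equation}
By density this holds for all $a\in C^1([0,T]\times\XX)$.

For (i), let $a\ge0$ solve $\partial_ta+\mathsf Ha+2a\,\mathsf H\log\omega=0$ with
$a_T=1$. Then $a_0=(\langle\eta\rangle/\langle\eta_T\rangle)^{2s}$. The measure
$\mathfrak d$ is non-negative, and it vanishes if $\kappa\equiv0$.

For (ii) we have $\omega=1$, and $\mathfrak d=2|\eta|^2\fm_t\ud t$ on
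$\{|\eta|<\infty\}$ because $\kappa=\hbar^2$. Let $a$ solve
$\partial_ta+\mathsf Ha=2|\eta|^2a$, with $a_T\in[0,1]$ smooth and compactly supported in
$\eta$. Then \eqref{eq:weak} gives
\[
 \fm_T(\XX)\ge\int a_T(x_T,\eta_T)\exp\Bigl(-2\int_0^T|\eta_t|^2\ud t\Bigr)\ud\fm ,
\]
and we let $a_T$ increase to one. In both cases $\|g_T\|^2\to\fm_T(\XX)$, and the
resulting bounds do not depend on the further extraction. This proves the lemma.
\end{proof}

\end{document}
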